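\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teor}{\sc Theorem}
\newtheorem{lema}{\sc Lemma}[section]
\newtheorem{prop}[lema]{\sc Proposition}
\newtheorem{coro}[lema]{\sc Corollary}
\newtheorem{teo}[lema]{\sc Theorem}
\newtheorem{obs}[lema]{\sc Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[DYNAMICAL COHERENCE IS NEITHER OPEN NOR CLOSED]
{DYNAMICAL COHERENCE IS NEITHER OPEN NOR CLOSED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integrability of the center bundle of a partially
hyperbolic diffeomorphism can be lost both by perturbing and by passing
to a limit. In every dimension $n\geq4$ there is a volume preserving
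diffeomorphism with uniquely integrable center which is a $C^\infty$
limit of dynamically incoherent ones. In dimension six such a
diffeomorphism can be a limit of robustly incoherent ones, and a limit of
coherent diffeomorphisms may have no center foliation at all.

The second construction also gives a dynamically coherent partially
hyperbolic diffeomorphism of a closed simply connected manifold.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is {\em partially
hyperbolic} if $Df$ preserves a continuous splitting
$TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and, for some Riemannian
metric, all unit vectors $v^\sigma\in E^\sigma_x$ satisfy
$$\|Df\,v^s\|<\min\{1,\|Df\,v^c\|\},\qquad
\max\{1,\|Df\,v^c\|\}<\|Df\,v^u\|.$$
It is {\em absolutely} partially hyperbolic if this remains true when the
three vectors are based at different points. Both conditions are $C^1$
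open, and a perturbation of $f$ is always considered with the continuation
of the splitting. Put $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$.
Foliations are continuous, with $C^1$ leaves. A bundle is {\em uniquely
integrable} if it is tangent to a foliation and each $C^1$ curve tangent
to it lies in a leaf. We call $f$ {\em dynamically coherent} if $E^{cs}$
and $E^{cu}$ are tangent to invariant foliations.

The strong bundles are always uniquely integrable. For the other three,
Rodriguez Hertz, Rodriguez Hertz and Ures \cite{hhu1} obtained positive
results when $\dim E^c=1$, and stressed that the topological study of
these systems depends on integrability. Coherence is now known to fail in
general, even in dimension three \cite{hhu2,bghp,bffp}. It has remained
unknown whether it can be lost under deformation. By the theory of Hirsch,
Pugh and Shub \cite[\S7]{hps}, it survives $C^1$ perturbations when the
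center foliation is plaque expansive, for instance when it is $C^1$. It
survives along whole paths of partially hyperbolic diffeomorphisms that
start at a linear Anosov map \cite{fps} or at a discretized Anosov flow
\cite{mar}. The general question of its persistence goes back to
\cite{hps}; see also \cite{bw,fps}.

We prove that coherence is neither an open nor a closed property, in any
$C^r$ topology with $1\leq r\leq\infty$. All our examples are $C^\infty$
and absolutely partially hyperbolic.

\begin{teor}\label{open}
For every $n\geq4$ there is a volume preserving partially hyperbolic
diffeomorphism $f$ of a closed $n$-manifold such that $E^{cs}$, $E^{cu}$
and $E^c$ are uniquely integrable, and $f$ is a $C^\infty$ limit of volume
preserving partially hyperbolic diffeomorphisms which are not dynamically
coherent.
\end{teor}

\begin{teor}\label{paths}
There are two smooth paths $f_b$ and $f'_b$, $|b|\leq\frac14$, of
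partially hyperbolic diffeomorphisms of closed six-manifolds with the
following properties.
\begin{enumerate}
\item The bundles $E^{cs}$, $E^{cu}$ and $E^c$ are uniquely integrable for
$f_b$ if $b\leq0$, and for $f'_b$ if $b<0$.
\item For all the other parameters, neither $E^c$ nor $E^{cs}$ is tangent
to a foliation, invariant or not.
\item For $b>0$, no diffeomorphism $C^1$ close to $f_b$ is dynamically
coherent.
\end{enumerate}
\end{teor}

So the conclusion of the stability theorem of \cite{hps} is false without
plaque expansivity. The coherent map $f_0$ lies in the closure of an open
set of incoherent maps, and the incoherent map $f'_0$ is a limit of
coherent ones.

Brin, Burago and Ivanov \cite{bbi} used coherence to exclude partially
hyperbolic diffeomorphisms from $S^3$, and this hypothesis was removed in
\cite{bi}. Gogolev, Ontaneda and Rodriguez Hertz \cite{gor} found a simply
connected example in dimension six. Its center bundle is complementary to
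the fibers of a torus bundle over a simply connected base, so it is not
integrable: a center foliation would trivialize the bundle. The method of
Theorem \ref{paths} shows that, in high dimension, integrability does not
restore the obstruction.

\begin{teor}\label{simply}
There is a smooth flow on a closed simply connected manifold of dimension
$17$ whose time-one map is partially hyperbolic, with
$\dim E^s=\dim E^u=1$ and with $E^{cs}$, $E^{cu}$ and $E^c$ uniquely
integrable.
\end{teor}

The map in Theorem \ref{open} comes from a fiberwise geodesic flow, an
object studied in \cite{fg}. Its perturbations induce on the fibers maps
like those that Bonatti, Gogolev, Hammerlindl and Potrie \cite{bghp}
obtain from slowly varying metrics, and we quote their incoherence from
\cite{bffp}. Theorems \ref{paths} and \ref{simply} build on the shear
between a repelling and an attracting hypersurface introduced in
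\cite{hhu2} (see also \cite{ham}), and on Reeb's turbulization. The new
point is that we replace the Anosov map of \cite{hhu2} by an Anosov flow.
The dynamics on the repelling hypersurface then becomes a free parameter,
which decides whether nearby leaves spiral around the hypersurface or run
into it.

In our examples $\dim E^c\geq2$, the value two being attained in Theorem
\ref{open} for $n=4$. We do not decide whether coherence is open or closed
when $\dim E^c=1$, nor among accessible diffeomorphisms.

\section{Preliminaries}

Let a flow on a compact space lift to a linear flow $A_t$ on a vector
bundle $E$. We say that $E$ has {\em exponents at most $a$} if for each
$\eps>0$ there is $C$ such that $\|A_tv\|\leq Ce^{(a+\eps)t}\|v\|$ for all
$v\in E$ and $t\geq0$. Having {\em exponents at least $a$} is defined by
the inequality $\|A_tv\|\geq C^{-1}e^{(a-\eps)t}\|v\|$. We use two standard
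facts.
\begin{enumerate}
\item[(a)] It is enough to check these bounds over a compact invariant set
that contains all $\omega$-limit sets. Indeed, the best constants are the
extreme Lyapunov exponents of the invariant measures \cite{sch}.
\item[(b)] Let $F\subset E$ be an invariant subbundle. Suppose that one of
$F$, $E/F$ has exponents at most $a$ and the other has exponents at least
$a'>a$. Then $F$ has a continuous invariant complement. It is the fixed
point of the graph transform, which is a contraction for large positive or
large negative times.
\end{enumerate}

Given a smooth flow on a closed manifold $M$, call a continuous invariant
hyperplane field $H$ {\em dominated} if $H$ has exponents at most $1$ and
$TM/H$ has exponents at least $2$. By (b), $H$ then has an invariant
complementary line field with exponents at least $2$.

\begin{lema}\label{ph}
If $H$ is dominated for a flow and $H'$ is dominated for the reversed
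flow, then the time-one map is absolutely partially hyperbolic, with
$E^{cs}=H$ and $E^{cu}=H'$.
\end{lema}

\begin{proof}
Let $E^u$ and $E^s$ be the invariant complements of $H$ and $H'$. Vectors
outside $H$ grow exponentially in the future, so $E^s\subset H$. Likewise
$E^u\subset H'$. Hence $E^c=H\cap H'$ is complementary to $E^s\oplus E^u$,
and its exponents lie between $-1$ and $1$. The usual averaging along
orbits gives the required metric.
\end{proof}

The next lemma is our criterion for integrability. From now on, tangent
curves are piecewise $C^1$.

\begin{lema}\label{unique}
Let $D\subset\R^m$ be a ball centered at $0$, and let $H$ be a continuous
hyperplane field on $D\times(-1,1)$ transverse to the vertical segments.
Suppose that no curve tangent to $H$ joins two distinct points of a
vertical segment. Then $H$ is uniquely integrable near the origin.
\end{lema}

\begin{proof}
Write $H$ as $dz=\sum q_i(x,z)\,dx_i$. Let $D'\subset D$ be a small ball
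around $0$, $x\in D'$ and $|z_0|<\frac12$. By Peano's theorem, the segment
from $0$ to $x$ lifts to a tangent curve starting at $(0,z_0)$. Call its
endpoint $(x,\zeta(x,z_0))$. By hypothesis, every tangent curve that starts
at $(0,z_0)$ and ends above $x$ ends at this point. Therefore $\zeta$ is
well defined, injective in $z_0$ and, by the Arzel\`a--Ascoli theorem,
continuous. Moreover, a tangent curve above $D'$ that meets the graph of
$\zeta(\cdot,z_0)$ stays in it. Applying this to lifts of coordinate
lines, we get $\partial\zeta/\partial x_i=q_i(x,\zeta)$. So the graphs are
$C^1$ and tangent to $H$, and $(x,z_0)\mapsto(x,\zeta(x,z_0))$ is a
foliation chart.
\end{proof}

\begin{obs}\label{center}
Unique integrability is a local property. If $E^{cs}$ and $E^{cu}$ are
uniquely integrable, their foliations are invariant, so $f$ is dynamically
coherent. The intersections of their leaves show that $E^c$ is uniquely
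integrable too.
\end{obs}

\section{Conservative perturbations}

Let $S$ be a closed orientable surface of genus at least two, and let
$\psi$ be a diffeomorphism of $S$ in a pseudo-Anosov mapping class. The
space of hyperbolic metrics on $S$ is connected, so there is a smooth
family $(m_t)_{t\in\R}$ of such metrics with $m_{t+1}=\psi^*m_t$. Define
$$M=\{(v,t)\in TS\times\R:\ |v|_{m_t}=1\}\big/\,(v,t+1)\sim(D\psi\,v,t).$$
This closed four-manifold has a fibration $p:M\to\R/\Z$ whose fibers are
the unit tangent bundles of the metrics $m_t$. Their geodesic flows form a
smooth flow $\Phi_s$ on $M$, with generator $X$. It preserves the volume
$\omega$ given by the Liouville measures of the fibers and $dt$. Let
$f=\Phi_1$.

\begin{lema}\label{split}
The map $f$ is absolutely partially hyperbolic, and $E^s$, $E^u$ are
tangent to the horocycles of the fibers. The bundle $E^c$ is spanned by
$X$ and a continuous vector field $T$ such that $dp(T)=1$ and
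$$D\Phi_s\,T=T+a_sX,\qquad |a_s|\leq C(1+|s|).$$
\end{lema}

\begin{proof}
We have $\ker dp=E^s\oplus\R X\oplus E^u$, where $E^s$ and $E^u$ are the
smooth horocyclic line fields. On them $D\Phi_s$ multiplies lengths by
$e^{-s}$ and $e^s$. As $p\circ\Phi_s=p$, the action on $TM/\ker dp$ is
isometric. Apply (b) to the image of $E^u$ in $TM/(E^s\oplus\R X)$. We get
an invariant hyperplane field $E^{cs}\supset E^s\oplus\R X$ transverse to
$E^u$. Define $E^{cu}$ symmetrically.

Then $E^c=E^{cs}\cap E^{cu}$ is a plane field that contains $X$ and is
complementary to $E^s\oplus E^u$. So it has a continuous section $T$ with
$dp(T)=1$. The invariance of $dp$ gives $D\Phi_sT=T+a_sX$. Here $a_s$ is a
continuous additive cocycle, whence the bound. In particular the exponents
of $E^c$ are zero.
\end{proof}

\begin{lema}\label{coherent}
The bundles $E^{cs}$ and $E^{cu}$ of $f$ are uniquely integrable.
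\end{lema}

\begin{proof}
Let $\tilde S$ be the universal cover of $S$. We work in the cover
$$\tilde M=\{(v,t)\in T\tilde S\times\R:\ |v|_{m_t}=1\}$$
of $M$. Each $m_t$ is bi-Lipschitz equivalent to $m_0$, so the
$m_t$-geodesic ray of $v$ is an $m_0$-quasigeodesic. By the Morse lemma it
has an endpoint $\xi(v,t)$ in the circle at infinity of $(\tilde S,m_0)$.
The map $\xi$ is injective on each unstable horocycle.

We claim that $\xi$ is constant along every $C^1$ curve
$\gamma:[0,1]\to\tilde M$ tangent to $E^{cs}$. Decompose $\gamma'$ along
$E^s$, $X$ and $T$. By Lemma \ref{split}, for $s\geq0$,
$$D\Phi_s\,\gamma'(\tau)=k(s,\tau)X+w(s,\tau),$$
where $k$ is continuous, $|k|\leq C_1(1+s)$ and $\|w\|\leq C_1$. Given a
large $s_0$, use Peano's theorem to solve
$$s'(\tau)=-k(s(\tau),\tau),\qquad s(0)=s_0.$$
The derivative of $\log(1+s(\tau))$ is at most $C_1$ in absolute value. So
the solution exists on $[0,1]$ and satisfies
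$1+s(\tau)\geq e^{-C_1}(1+s_0)$.

The curve $\tau\mapsto\Phi_{s(\tau)}(\gamma(\tau))$ has velocity
$w(s(\tau),\tau)$, hence length at most $C_1$. Its $t$-coordinate is that
of $\gamma$, and so stays in a fixed compact interval. Thus its projection
to $\tilde S$ has $m_0$-length bounded independently of $s_0$. Letting
$s_0\to\infty$, we see that the rays of $\gamma(0)$ and $\gamma(1)$ come
within bounded distance of each other arbitrarily far out. Hence they have
the same endpoint, and the claim follows.

Now Lemma \ref{unique} applies to $E^{cs}$ in any small chart whose
vertical segments are unstable horocycles. For $E^{cu}$, reverse time.
\end{proof}

We shall use the following theorem of Barthelm\'e, Fenley, Frankel and
Potrie, which extends a result of \cite{bghp}.

\begin{teo}[\cite{bffp}]\label{bffp}
A partially hyperbolic diffeomorphism of the unit tangent bundle of $S$
that induces a pseudo-Anosov mapping class on $S$ is not dynamically
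coherent.
\end{teo}

\begin{proof}[Proof of Theorem \ref{open}]
Suppose first that $n=4$. By Lemmas \ref{split} and \ref{coherent} and
Remark \ref{center}, only the perturbations remain to be constructed.

Choose a smooth vector field $T_0$ with $dp(T_0)=1$. By Gauss--Bonnet all
fibers have the same volume, so $\operatorname{div}_\omega T_0$ has zero
integral on each of them. Solving a Poisson equation on each fiber, we
find a smooth field $T_1$ tangent to the fibers such that $T_0+T_1$ is
divergence free. Its flow $\Psi_\tau$ preserves $\omega$, and
$p\circ\Psi_\tau=p+\tau$. Let
$$g=\Psi_{1/N}\circ f.$$
These maps preserve $\omega$ and tend to $f$ in the $C^\infty$ topology as
$N\to\infty$. Fix $N$ large enough for $g$ to be partially hyperbolic.

Since $dp\circ Dg=dp$, the bundles $E^s_g$ and $E^u_g$ lie in $\ker dp$.
Hence $E^c_g$ is transverse to the fibers. The iterate $g^N$ preserves the
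fiber $M_0=p^{-1}(0)$. Its restriction $h$ to $M_0$ is partially
hyperbolic, with splitting
$$TM_0=E^s_g\oplus(E^c_g\cap TM_0)\oplus E^u_g.$$
Replacing $f$ by $\Phi_s$, $0\leq s\leq1$, in the definition of $g$ gives
an isotopy from $h$ to $\Psi_1|_{M_0}$, the monodromy of $p$. So $h$
induces the class of $\psi^{\pm1}$ on $S$.

If $g$ had invariant foliations tangent to $E^{cs}_g$ and $E^{cu}_g$, they
would be transverse to $M_0$. Their traces on $M_0$ would make $h$
dynamically coherent, contrary to Theorem \ref{bffp}.

For $n>4$, multiply $f$ and $g$ by the identity of $\T^{n-4}$. Invariant
foliations for the product would again induce invariant foliations for $g$
on a slice $M\times\{\mathrm{pt}\}$.
\end{proof}

\section{Integrability along paths}

Let $G$ be a simply connected Lie group with Lie algebra $\g$, let
$\Gamma$ be a cocompact lattice, and let $Y=\Gamma\backslash G$. Each
$Z\in\g$ is a vector field on $Y$. Its flow is $y\mapsto y\exp(tZ)$, and
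the derivative of this flow in the left invariant frame is $e^{-t\ad Z}$.

We shall have $\g=\R U\oplus\p$, where $\p$ is a subalgebra containing an
element $X$ such that $[X,U]=-2U$ and the eigenvalues of $-\ad X$ on $\p$
have nonpositive real part. The connected subgroup $P$ with Lie algebra
$\p$ will be closed, with $G/P\cong\R$. Let $o\in G/P$ be the base point,
and let $\F$ be the codimension one foliation of $Y$ by orbits of $P$. The
flow of $X$ is tangent to $\F$. It has exponents at most $0$ on $T\F$ and
exponent $2$ on $TY/T\F$.

Call $Z\in U+\p$ {\em admissible} if the eigenvalues of $\ad Z$ have real
part in $[-1,1]$. Since $Z\notin\p$, the curve $t\mapsto\exp(tZ)\cdot o$
in $G/P$ is strictly monotone. We say that $Z$ {\em escapes} if this curve
is unbounded as $t\to+\infty$. Otherwise it converges. We need three
examples; in the first two $|b|\leq\frac14$.

\smallskip
\noindent{\em Example A.} The algebra has basis $X,U,S$, with $[X,S]=2S$
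and $[U,S]=0$, and $\p=\langle X,S\rangle$. The manifold $Y$ is the mapping
torus of a hyperbolic automorphism of $\T^2$ with positive eigenvalues.
The element $Z_b=U+bX$ is admissible, because $\ad Z_b$ has eigenvalues
$0,\pm2b$. In the coordinate $x\mapsto\exp(xU)\cdot o$ it acts on $G/P$ as
$(1-2bx)\partial_x$. So {\em $Z_b$ escapes if and only if $b\leq0$}.

\smallskip
\noindent{\em Example B.} The group is the universal cover of $SL(2,\R)$,
with
$$X=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
U=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
S=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad \p=\langle X,S\rangle.$$
Here $G/P$ is the universal cover of the projective line. The element
$Z_b=U+bS$ is admissible, because $\ad Z_b$ has eigenvalues
$0,\pm2\sqrt b$. It has no zero on the projective line exactly when it has
no real eigenvector. So {\em $Z_b$ escapes if and only if $b<0$}.

\smallskip
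\noindent{\em Example C.} The manifold $Y$ is the mapping torus of the
automorphism of $\T^3$ given by the companion matrix of $x^3-x-1$. This
matrix has a real eigenvalue $\lambda>1$ and two complex ones of modulus
$\lambda^{-1/2}$. We have $\g=\R X\ltimes\R^3$, and we scale $X$ so that
$-\ad X$ has on $\R^3$ the eigenvalue $2$, with eigenvector $U$, and two
eigenvalues of real part $-1$. The subalgebra $\p$ is spanned by $X$ and
the invariant plane. The element $U$ is admissible and acts on $G/P$ by
translations, so {\em $U$ escapes}.

\begin{lema}\label{collar}
Let $Z$ be admissible, $c\in\R$ and $\eps>0$. For $0<r<\eps$ put
$t(r)=c-\frac12\log r$ and $\pi(y,r)=y\exp(t(r)Z)$. Let $H_Z$ be the
hyperplane field on $Y\times[0,\eps)$ that is tangent to the foliation
$\pi^{-1}(\F)$ for $r>0$, and to $Y\times\{0\}$ for $r=0$. Then:
\begin{enumerate}
\item $H_Z$ is continuous.
\item If $B\subset Y$ is a small ball, no tangent curve in
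$B\times(0,\eps)$ joins two distinct points with the same $Y$-coordinate.
\item If $Z$ escapes, every tangent curve that meets $Y\times\{0\}$ is
contained in it.
\item If $Z$ does not escape, there is a tangent curve $r\mapsto(y(r),r)$,
defined for small $r>0$, such that $y(r)$ converges as $r\to0$.
\end{enumerate}
\end{lema}

\begin{proof}
Let $\upsilon$ be the linear form on $\g$ with kernel $\p$ and
$\upsilon(U)=1$. For $\xi\in\g$ we have
$D\pi(\xi+\dot r\partial_r)=e^{-t(r)\ad Z}\xi+t'(r)\dot rZ$. So, for
$r>0$, the field $H_Z$ is given by
\begin{equation}\label{slope}
\dot r=2r\,\upsilon\big(e^{-t(r)\ad Z}\xi\big).
\end{equation}
Now $r=e^{2c-2t(r)}$, whereas $\|e^{-t\ad Z}\|\leq Ce^{3t/2}$ for
$t\geq0$. The right-hand side of \eqref{slope} therefore tends to $0$ with
$r$, uniformly for $\|\xi\|\leq1$. This proves (1).

Put $q(r)=\exp(t(r)Z)\cdot o$. The lift of $\pi^{-1}(\F)$ to
$G\times(0,\eps)$ is the foliation by level sets of the submersion
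$$F(g,r)=g\cdot q(r)\in G/P.$$
As $F$ is injective in $r$, we get (2).

If (3) failed, there would be a tangent arc with $r>0$ except at its final
point. Along a lift of this arc $F$ is constant and $g$ stays in a compact
set. Then $q(r)=g^{-1}\cdot F$ stays bounded as $r\to0$, so $Z$ does not
escape.

Finally, suppose that $q(r)\to q_0$ as $r\to0$. Since $G$ is transitive on
$G/P$, there is a smooth map $\sigma$ from a neighborhood of $q_0$ to $G$
with $\sigma(q)\cdot q=q_0$. Then $F(\sigma(q(r)),r)$ is constant, and
$y(r)=\Gamma\sigma(q(r))$ proves (4).
\end{proof}

\begin{coro}\label{spiral}
Let $H$ be a hyperplane field on $\Sigma\times(-\eps,\eps)$. Suppose that
on each of the halves $r\geq0$ and $r\leq0$ it is the pullback of a field
$H_Z$ by a map $(x,r)\mapsto(\varphi(x),|r|)$, where
$\varphi:\Sigma\to Y$ is a submersion. The data may differ on the two
halves. Then $H$ is continuous. If both elements $Z$ escape, $H$ is
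uniquely integrable.
\end{coro}

\begin{proof}
Continuity is Lemma \ref{collar}(1). For $r\neq0$ the field is smooth and
integrable. Near a point with $r=0$, take a small chart whose vertical
segments are the $r$-lines. By Lemma \ref{collar}(3), a tangent curve lies
either in $\{r=0\}$ or in one open half. By Lemma \ref{collar}(2), the
hypothesis of Lemma \ref{unique} holds.
\end{proof}

We now make these fields invariant. Let $N=Y\times\R/2\Z$, with
$r\in[-1,1]$. Choose a smooth odd function $\rho$ on $\R/2\Z$ that is
positive on $(0,1)$ and equals $2r$ near $0$. Choose smooth even functions
$\chi_0,\chi_1\geq0$ such that $\chi_0$ is supported in $|r|<\frac13$ and
equals $1$ near $0$, while $\chi_1$ is supported in $|r|>\frac23$ and
equals $1$ near $\pm1$. For an admissible $Z$, consider the vector field
$$V=\rho(r)\,\partial_r+\chi_0(r)Z+\chi_1(r)X .$$
For $r\neq0$ define
$$t(r)=\int_{|r|}^1\frac{\chi_0}{\rho},\qquad \pi(y,r)=y\exp(t(r)Z).$$
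Let $H$ be tangent to $\pi^{-1}(\F)$ for $r\neq0$, and to
$\Sigma=Y\times\{0\}$ for $r=0$. Near $0$ we have
$t(r)=c-\frac12\log|r|$, so $H$ is as in Corollary \ref{spiral}. It is
symmetric under $r\mapsto-r$.

\begin{lema}\label{dominated}
The field $H$ is invariant and dominated for the flow of $V$.
\end{lema}

\begin{proof}
We have $\rho t'=-\chi_0$, and $t=0$ on the support of $\chi_1$. Hence
$$D\pi(V)=(\rho t'+\chi_0)Z+\chi_1X=\chi_1X.$$
So, outside the invariant hypersurface $\Sigma$, the field $V$ is tangent
to the smooth foliation $\pi^{-1}(\F)$. Thus $H$ is invariant.

Every $\omega$-limit set lies in $\{r=0\}$ or in $\{r=1\}$. Near the first
set $V=2r\partial_r+Z$. There $H=T\Sigma$ has exponents at most $1$ and
the quotient has exponent $2$. Near the second set $V=\rho\,\partial_r+X$,
with $\rho'(1)\leq0$. There $H=\p\oplus\R\partial_r$ has exponents at most
$0$ and the quotient has exponent $2$. We conclude by (a).
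\end{proof}

Let $\Phi^b_t$ be the flow obtained from $Z_b$ in Example A or B. Choose a
linear automorphism $A$ of $\T^2$ with eigenvalues $\mu^{\pm1}$, where
$\mu>e^2$ and $\mu>\|D\Phi^b_{-1}\|$ for all $|b|\leq\frac14$. Denote the
map $\Phi^b_1\times A$ of $N\times\T^2$ by $f_b$ in Example A, and by
$f'_b$ in Example B. By Lemma \ref{dominated} it is absolutely partially
hyperbolic. Its bundle $E^u$ is the sum of $E^u_A$ and the invariant
complement of $H$, and
\begin{equation}\label{bundles}
E^s=E^s_A,\quad E^c=H,\quad E^{cs}=H\oplus E^s_A,\quad
E^{cu}=TN\oplus E^u_A .
\end{equation}

\begin{prop}\label{robust}
If $b>0$ and $g$ is $C^1$ close to $f_b$, then $E^{cs}_g$ is not tangent
to any foliation.
\end{prop}

\begin{proof}
Choose $\delta>0$ such that $V=2r\partial_r+Z_b$ for $|r|\leq\delta$, and
let $C_0=Y\times[-\delta,\delta]\times\T^2$. Then $f_b^{-1}$ maps $C_0$
onto $\{|r|\leq e^{-2}\delta\}$. On $C_0$ it preserves the six line fields
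$$E^s_A,\quad \R S,\quad \R Z_b,\quad \R U,\quad \R\partial_r,\quad E^u_A,$$
which we take to be orthogonal. Their forward exponents are $-\log\mu$,
$-2b$, $0$, $2b$, $2$ and $\log\mu$. So the sum $E^{uu}$ of the last three
is expanded, and dominates the sum of the first three. By \eqref{slope},
$E^{cs}$ is transverse to $E^{uu}$, and their intersection is spanned by
\begin{equation}\label{line}
-U-2re^{2bt(r)}\partial_r ,
\end{equation}
where the second term is $0$ at $r=0$. Along this vector field $|r|$
decreases on {\em both} sides of $r=0$.

Let $g$ be close to $f_b$. The sets $C_n=g^{-n}(C_0)$ are nested, their
intersection $R$ is compact and invariant, and
$C_1\supset\{|r|\leq e^{-3}\delta\}$. By the cone criterion, $C_0$ carries
a continuous bundle $E^{uu}_g$ close to $E^{uu}$, which $Dg^{-1}$
preserves and contracts by a factor $\theta<1$. The line field
$\ell=E^{cs}_g\cap E^{uu}_g$ is close to \eqref{line}, and we orient it
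accordingly. It is preserved by $Dg^{-1}$, together with its orientation.

By a positive curve we mean a positively oriented curve tangent to $\ell$.
Along such curves $|r|$ decreases at a definite rate in the region
$e^{-3}\delta\leq|r|\leq\delta$. So they cannot leave $C_0$, and there is
$K$ such that they enter $C_1$ within length $K$. By invariance, a positive
curve starting in $C_n$ cannot leave $C_n$, and it enters $C_{n+1}$ within
length $K\theta^n$. Consequently it enters $R$ within length
$K\theta^n/(1-\theta)$, and it remains in $R$ from then on.

Let $\Delta$ be the local strong unstable manifold of a point $x\in R$
associated with $E^{uu}_g$. It is a three-dimensional disk tangent to
$E^{uu}_g$. Suppose that $E^{cs}_g$ is tangent to a foliation. This
foliation is transverse to $\Delta$, so it cuts out a foliation of
$\Delta$ by curves tangent to $\ell$. Moving along them at unit speed
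defines a continuous local flow $\phi_s$ on $\Delta$. Fix a small $s>0$,
and then $n$ with $K\theta^n/(1-\theta)<s$. The local homeomorphism
$\phi_s$ sends a small neighborhood of $x$ in $\Delta\cap C_n$ into $R$.
So $R$ contains an open subset of $\Delta$.

Iterating $g$, we find that $R$ contains arbitrarily large balls of strong
unstable manifolds. Their tangent spaces are close to $E^{uu}$, which
contains $\partial_r$. Following the gradient of $r$ in such a ball we
leave $C_0$. This contradicts $R\subset C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{paths}]
If $Z_b$ escapes, then $H$ is uniquely integrable by Corollary
\ref{spiral}. By \eqref{bundles}, so are $E^c$, $E^{cs}$ and $E^{cu}$.
In view of Examples A and B, this proves (1). Item (3) follows from
Proposition \ref{robust}.

For (2), assume that $Z_b$ does not escape. Let $E$ be $E^c$ or $E^{cs}$,
and suppose that it is tangent to a foliation. Fix $w\in\T^2$. By Lemma
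\ref{collar}(4) and the symmetry of $H$, the curves
$$c_\pm(r)=(y(r),\pm r,w),\qquad r>0,$$
are tangent to $E$, and they converge to the same point
$x\in\Sigma\times\T^2$ as $r\to0$. They lie in the region where $E$ is
smooth and integrable, so they follow leaves of the foliation. Hence, in a
foliation chart at $x$, each of them lies for small $r$ in a single
plaque. By continuity this is the plaque of $x$.

This plaque is a $C^1$ submanifold whose tangent space at $x$ does not
contain $\partial_r$. So the projection that forgets $r$ is injective on
it near $x$. But $c_+(r)$ and $c_-(r)$ are distinct points with the same
projection, a contradiction.
\end{proof}

\section{Simply connected manifolds}

In Corollary \ref{spiral}, the foliations on the two sides of the compact
leaf need not be related. We use this to pass from one Anosov flow to
another. Each of them is then free to be capped off on the side where it
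is not used.

\begin{proof}[Proof of Theorem \ref{simply}]
Let $Y_1,\dots,Y_4$ be copies of the four-manifold $Y$ of Example C, with
vector fields $X_i$, $U_i$. The manifold $Y\times Y$ is parallelizable, so
its Stiefel--Whitney and Pontryagin numbers vanish, and it bounds a
compact connected oriented manifold $W$ \cite{wall}. After surgeries on
interior circles, $W$ is simply connected. Define
$$M=(Y_1\times Y_2\times W)\ \cup\
\big(Y_1\times Y_2\times Y_3\times Y_4\times[-3,3]\big)\ \cup\
(W\times Y_3\times Y_4),$$
where $\partial W$ is identified with $Y_3\times Y_4$ at $r=-3$, and with
$Y_1\times Y_2$ at $r=3$. This is a closed manifold of dimension $17$. By
van Kampen's theorem, $\pi_1(M)$ is generated by the groups $\pi_1(Y_i)$,
and each of them dies in one of the two caps. So $M$ is simply connected.

Choose smooth functions as follows.
\begin{itemize}
\item $\rho$ is even and equals $2(r+1)$ near $-1$. It is positive for
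$|r|<1$, negative for $1<|r|<\frac52$, and zero for $|r|\geq\frac52$.
\item $\chi\geq0$ is even, is supported in $(-\frac14,\frac14)$, and
equals $1$ near $0$.
\item $\eta$ equals $0$ on $(-\infty,\frac13]$ and $1$ on
$[\frac23,\infty)$.
\end{itemize}
On the middle piece put
\begin{align*}
V=\rho(r)\,\partial_r&+\chi(r+1)(U_1+U_3)+\eta(-r-1)X_1+\eta(r+1)X_3\\
&-\chi(r-1)(U_4+U_2)-\eta(r-1)X_4-\eta(1-r)X_2 .
\end{align*}
This equals $X_1-X_2$ for $r\leq-\frac52$ and $X_3-X_4$ for
$r\geq\frac52$. We extend $V$ to the caps by the same two formulas.

Let $\Sigma=\{r=-1\}$. Let $t(r)$, $r\neq-1$, be the smooth function that
vanishes for $|r+1|\geq\frac14$ and satisfies $\rho t'=-\chi(r+1)$. Near
$-1$ it has the form $c_\pm-\frac12\log|r+1|$. Define a submersion
$\pi:M\setminus\Sigma\to Y$ by
$$\pi=y_1\exp(t(r)U)\ \text{ for }r<-1,\qquad
\pi=y_3\exp(t(r)U)\ \text{ for }r>-1,$$
and by $\pi=y_1$, respectively $\pi=y_3$, on the caps. Let $H$ be tangent
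to $\pi^{-1}(\F)$ outside $\Sigma$, and equal to $T\Sigma$ on $\Sigma$.
Since $U$ escapes, Corollary \ref{spiral} shows that $H$ is continuous and
uniquely integrable. As in Lemma \ref{dominated}, $D\pi(V)$ is a multiple
of $X$, so $H$ is invariant.

The coordinate $r$ is monotone along orbits. So all $\omega$-limit sets
lie in the following four invariant sets, on which we list the dynamics
and the exponents.
$$\begin{array}{l|l|c|c}
\text{set}&V&\text{on }H&\text{on }TM/H\\ \hline
r\leq-\frac52\text{ and its cap}&X_1-X_2&\leq1&2\\[2pt]
r=-1&2(r+1)\partial_r+U_1+U_3-X_2&\leq1&2\\[2pt]
r=1&-2(r-1)\partial_r+X_3-U_2-U_4&\leq0&2\\[2pt]
r\geq\frac52\text{ and its cap}&X_3-X_4&\leq1&2
\end{array}$$
In the two middle rows the formula for $V$ holds in a neighborhood of the
set. We have used that the flow of $-X$ has exponents at most $1$ on $TY$,
and that the flow of $U$ has exponents $0$. The quotient $TM/H$ is
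represented in the four rows by $U_1$, $\partial_r$, $U_3$ and $U_3$. By
(a), $H$ is dominated.

Changing $r$ to $-r$ and exchanging the indices $1\leftrightarrow4$ and
$2\leftrightarrow3$ turns the formula for $V$ into the formula for $-V$.
So the same construction gives a uniquely integrable hyperplane field $H'$
that is dominated for the reversed flow. By Lemma \ref{ph}, the time-one
map of $V$ is absolutely partially hyperbolic, with $E^{cs}=H$ and
$E^{cu}=H'$. Remark \ref{center} finishes the proof.
\end{proof}

\begin{obs}
Multiplying by the identity of a suitable closed manifold, we see that
every finitely presented group is the fundamental group of a closed
manifold carrying a dynamically coherent partially hyperbolic
diffeomorphism.
\end{obs}

\begin{thebibliography}{BGHP}

\bibitem[BFFP]{bffp} T. Barthelm\'e, S. Fenley, S. Frankel, R. Potrie,
{\em Dynamical incoherence for a large class of partially hyperbolic
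diffeomorphisms}, Ergodic Theory Dynam. Systems 41 (2021), 3227--3243.

\bibitem[BGHP]{bghp} C. Bonatti, A. Gogolev, A. Hammerlindl, R. Potrie,
{\em Anomalous partially hyperbolic diffeomorphisms III: abundance and
incoherence}, Geom. Topol. 24 (2020), 1751--1790.

\bibitem[BBI]{bbi} M. Brin, D. Burago, S. Ivanov, {\em On partially
hyperbolic diffeomorphisms of 3-manifolds with commutative fundamental
group}, in Modern dynamical systems and applications, Cambridge Univ.
Press, 2004, 307--312.

\bibitem[BI]{bi} D. Burago, S. Ivanov, {\em Partially hyperbolic
diffeomorphisms of 3-manifolds with abelian fundamental groups}, J. Mod.
Dyn. 2 (2008), 541--580.

\bibitem[BW]{bw} K. Burns, A. Wilkinson, {\em Dynamical coherence and
center bunching}, Discrete Contin. Dyn. Syst. 22 (2008), 89--100.

\bibitem[FG]{fg} F. T. Farrell, A. Gogolev, {\em On bundles that admit
fiberwise hyperbolic dynamics}, Math. Ann. 364 (2016), 401--438.

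\bibitem[FPS]{fps} T. Fisher, R. Potrie, M. Sambarino, {\em Dynamical
coherence of partially hyperbolic diffeomorphisms of tori isotopic to
Anosov}, Math. Z. 278 (2014), 149--168.

\bibitem[GOR]{gor} A. Gogolev, P. Ontaneda, F. Rodriguez Hertz, {\em New
partially hyperbolic dynamical systems I}, Acta Math. 215 (2015),
363--393.

\bibitem[H]{ham} A. Hammerlindl, {\em Constructing center-stable tori},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 713--728.

\bibitem[HPS]{hps} M. Hirsch, C. Pugh, M. Shub, {\em Invariant manifolds},
Lecture Notes in Math. 583, Springer, 1977.

\bibitem[M]{mar} S. Martinchich, {\em Global stability of discretized
Anosov flows}, J. Mod. Dyn. 19 (2023), 561--623.

\bibitem[RRU1]{hhu1} F. Rodriguez Hertz, M. Rodriguez Hertz, R. Ures,
{\em Some results on the integrability of the center bundle for partially
hyperbolic diffeomorphisms}, arXiv:math/0609365.

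\bibitem[RRU2]{hhu2} F. Rodriguez Hertz, M. Rodriguez Hertz, R. Ures,
{\em A non-dynamically coherent example on $\T^3$}, Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1023--1032.

\bibitem[S]{sch} S. Schreiber, {\em On growth rates of subadditive
functions for semiflows}, J. Differential Equations 148 (1998), 334--350.

\bibitem[W]{wall} C. T. C. Wall, {\em Determination of the cobordism
ring}, Ann. of Math. 72 (1960), 292--311.

\end{thebibliography}

\end{document}
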